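\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cL{\mathcal{L}}
\def\dH{\dim_{\mathcal{H}}}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[The sharp threshold for curved pinned distances]{The sharp threshold in the variable coefficient pinned distance problem in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi(x,y)$, $x,y\in\R^2$, be a smooth function with cinematic curvature. We prove that for every Borel set $E\subset\R^2$ with $\dH(E)>1$, the set $\Phi(x,E)$ has positive Lebesgue measure for all $x$ outside a set of dimension at most
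$$\max\{5-3\dH(E),\ 2-\dH(E)\},$$
and that this bound is attained for every value of $\dH(E)$. In particular the Falconer threshold for this class of functions is exactly $\frac54$. The proof combines an $L^2$ estimate with the Furstenberg set theorem of Ren and Wang and with Mann's theorem on sumsets.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Distance sets and pinned distance sets}
Falconer's problem \cite{Fal85} asks how large the Hausdorff dimension of a compact set $E\subset\R^d$ must be to force $\{|x-y|:x,y\in E\}$ to have positive Lebesgue measure. A recent preprint of OpenAI \cite{OAI26} obtains the conjectured threshold $\frac d2$; see also \cite{ILLLR26}. The pinned problem asks for a single point $x\in E$ such that
$$\Delta_x(E)=\{|x-y|:y\in E\}$$
has positive measure. In the plane it is open.

\subsection{The $L^2$-method and the exponent $\frac54$}
Peres and Schlag \cite{PS00} solved the planar pinned problem for $\dH(E)>\frac32$. Liu \cite{Liu19} lowered this to Wolff's exponent $\frac43$ \cite{Wol99} by means of an $L^2$-identity, and Guth, Iosevich, Ou and Wang \cite{GIOW20} reached $\frac54$. Building on their work, Liu \cite{Liu20} proved that for $\dH(E)>1$ and $0<\tau<1$,
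\begin{equation}\label{liu}
\dH\{x:\dH(\Delta_x(E))<\tau\}\leq\max\{2+3\tau-3\dH(E),\ 2-\dH(E)\}.
\end{equation}
The exponent $\frac54$ is also known for smooth curved norms \cite{GIOW20} and for Riemannian surfaces \cite{ILX22}. Gan, Liu and Wu \cite{GLW26} recently found a proof without decoupling, and remarked on the surprise that it arrives at the same number.

\subsection{Variable coefficients}
Let $U,V\subset\R^2$ be open, and let $\Phi\in C^\infty(U\times V)$ be real valued with $\nabla_y\Phi\neq0$. Write $\Phi_x(y)=\Phi(x,y)$. Near any point we may assume $\partial_{y_2}\Phi\neq0$, after exchanging $y_1$ and $y_2$ if necessary. Put
$$\sigma=-\frac{\partial_{y_1}\Phi}{\partial_{y_2}\Phi},\qquad \cL=\partial_{y_1}+\sigma\,\partial_{y_2}.$$
The level curve of $\Phi_x$ through $y$ is a graph, and its first two derivatives at $y$ are $\sigma$ and $\cL\sigma$. We say that $\Phi$ has \emph{cinematic curvature} if
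\begin{equation}\label{cine}
\det(\nabla_x\sigma,\ \nabla_x\cL\sigma)\neq0
\end{equation}
everywhere. This is Sogge's condition \cite{Sog91} in graph form: the tangent and the curvature of a level curve at $y$ locally determine the pin $x$. It holds for $|x-y|$ off the diagonal.

Distance problems for general functions $\Phi$ are studied in \cite{PS00,EIT11,ITU21,IL19}, where the threshold $\frac32$ is obtained under transversality or rotational curvature assumptions. As far as we know, $\frac54$ has been proved only for distance functions. All proofs of it use Orponen's radial projection theorem \cite{Orp19}, which says that $\sigma(\cdot,y)$ typically maps a set of dimension $>1$ onto a set of positive measure. No such theorem holds under \eqref{cine} alone.

\subsection{Is $\frac54$ an artifact of the method?}
We show that it is not. It is the exact answer to the variable coefficient problem.

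\begin{thm}\label{main}
Suppose $\Phi$ has cinematic curvature, and let $E\subset V$ be a Borel set with $s=\dH(E)>1$. Then
$$\dH\{x\in U:|\Phi_x(E)|=0\}\leq\max\{5-3s,\ 2-s\}.$$
In particular, if $E\subset U\cap V$ and $s>\frac54$, then $|\Phi_x(E)|>0$ for some $x\in E$.
\end{thm}

\begin{thm}\label{sharp}
The function $\Phi(x,y)=y_2+x_1y_1+x_2y_1^2$ has cinematic curvature on $\R^2\times\R^2$, and the following hold.
\begin{enumerate}
\item[(i)] For every $s\in(1,2)$ there are compact sets $E,F\subset\R^2$ with $\dH(E)=s$, $\dH(F)=\max\{5-3s,2-s\}$ and $|\Phi(F\times E)|=0$.
\item[(ii)] There is a compact set $E\subset\R^2$ with $\dH(E)=\frac54$ such that $|\Phi_x(E)|=0$ for every $x\in E$.
\end{enumerate}
\end{thm}

Thus at $\tau=1$ both terms in \eqref{liu} hold for every function with cinematic curvature, and both are optimal in that class.

\begin{remark}
We do not settle the Euclidean pinned problem, and for $|x-y|$ Theorem \ref{main} gives the known exponent. Theorem \ref{sharp} shows that any progress below $\frac54$ must use more than the curvature of circles. It also shows that the unpinned theorem of \cite{OAI26} does not extend to all functions with cinematic curvature.
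\end{remark}

The proof of Theorem \ref{main} goes roughly as follows. Put $\gamma=s-1$ and consider a frequency $R$. A typical level curve meets $E$ in a set which branches at the scales $R^{-a}$, $a\in A$, where $A\subset[0,1]$ has measure $\gamma$. Describe a bad pin by the slope and the curvature of its level curve. An $L^2$ estimate shows that the slope cannot branch at the scales $R^{a-1}$, $a\in A$. The theorem of Ren and Wang \cite{RW23} then shows that the curvature cannot branch at the scales $R^{v-1}$, $v\in A+A$. By Mann's theorem \cite{Man42} these $v$ fill a proportion $\min\{2\gamma,1\}$ of $[0,1]$. Hence the bad pins have dimension at most $2-\gamma-\min\{2\gamma,1\}$.

Several ideas come from earlier work. Branching functions were used for distance sets by Keleti and Shmerkin \cite{KS19}. Our $L^2$ step is in the spirit of the multiscale estimates of \cite{Liu26,GLW26}. The exponent $\min\{3\gamma,1+\gamma\}$ was found by Orponen, Puliatti and Py\"or\"al\"a \cite{OPP24} for Fourier transforms of fractal measures on the parabola, also with the help of \cite{RW23}. Theorem \ref{sharp} adapts the lattice example that is sharp for their problem, a relative of the examples in \cite{Fal85,IS16}.

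\medskip
{\bf Notation.} We write $X\lesssim Y$ if $X\leq CY$ with $C$ independent of the large parameter $R$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. Also $t_+=\max\{t,0\}$ and $\log=\log_2$.

The number $R$ is always a power of $2$. For $a\geq0$, $\D_a$ is the family of dyadic intervals or squares of side $2^{-\lfloor a\log R\rfloor}\approx R^{-a}$, and $[v]_a$ is the one containing $v$.

We write $\|\lambda\|$ for the total variation of a measure, and $f_*\lambda$ for its image under $f$. An $s$-Frostman measure is a compactly supported probability measure with $\lambda(B(x,r))\lesssim r^s$. Finally $\pi_\zeta(z)=z_2+\zeta z_1$ for $z\in\R^2$, $\zeta\in\R$.

\section{Review of the theorems of Ren--Wang and Mann}

A family of $\delta$-cubes is a $(\delta,t,C)$-set if every ball of radius $r\geq\delta$ meets at most a proportion $Cr^t$ of them. The same term is used for $\delta$-tubes, by duality. Let $t\in(0,2]$, $q\in(0,1]$, and
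\begin{equation}\label{tau}
\tau=\min\Big\{1,\ t,\ \frac{t+q}2\Big\}.
\end{equation}

\begin{thm}[Ren--Wang, {\cite[Theorem 4.1]{RW23}}]\label{RW}
For every $\epsilon>0$ there is $\eta>0$ such that the following holds for small $\delta$. Suppose that each square of a nonempty $(\delta,t,\delta^{-\eta})$-set in $[0,1]^2$ meets all tubes of some $(\delta,q,\delta^{-\eta})$-set of $\approx M$ dyadic $\delta$-tubes. Then the total number of distinct tubes is $\gtrsim\delta^{-\tau+\epsilon}M$.
\end{thm}

We use it in the following standard form.

\begin{lem}\label{proj}
For all $C,\epsilon>0$ there is $\eta\in(0,\epsilon)$ such that the following holds for small $\delta$. Let $\lambda,\omega$ be measures of mass at most $1$ on $[-C,C]^2$ and $[-C,C]$, with
$$\lambda(B(z,r))\leq\delta^{-\eta}r^t,\qquad\omega(B(\zeta,r))\leq\delta^{-\eta}r^q,\qquad\delta\leq r\leq1.$$
For each $\zeta$ let $D_\zeta$ be a union of at most $\delta^{-\tau+\epsilon}$ intervals of length $\delta$, depending measurably on $\zeta$. Then
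$$\omega\times\lambda\{(\zeta,z):\pi_\zeta(z)\in D_\zeta\}\leq\delta^\eta.$$
\end{lem}

\begin{proof}
Suppose not. In each $\delta$-interval move the mass of $\omega$ to one point $\zeta$ where $\lambda(\pi_\zeta^{-1}D_\zeta)$ is at least its average. Pigeonhole the masses of these points and of the $\delta$-squares. We obtain a $(\delta,q,\delta^{-O(\eta)})$-set $\Theta$ of directions and a $(\delta,t,\delta^{-O(\eta)})$-set of squares, each of which meets $\pi_\zeta^{-1}D_\zeta$ for at least $M=\delta^{O(\eta)}\#\Theta$ directions $\zeta\in\Theta$. This involves only $\lesssim\delta^{-\tau+\epsilon}\#\Theta$ tubes. For small $\eta$ it contradicts Theorem \ref{RW}, applied with $\epsilon/2$.
\end{proof}

\begin{thm}[Mann, \cite{Man42}]\label{Mann}
Let $A,B$ be sets of nonnegative integers containing $0$, and let $0<\alpha\leq\frac12$. If $A$ and $B$ each have at least $\alpha k$ elements in $[1,k]$ for all $k\leq n$, then $A+B$ has at least $2\alpha n$ elements in $[1,n]$.
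\end{thm}

We need a version for functions.

\begin{lem}\label{sum}
Let $\gamma,\ell>0$, and let $p,q,W:[0,\ell]\to[0,1]$ be measurable, with $\int_0^tp\geq\gamma t$ and $\int_0^tq\geq\gamma t$ for all $t\leq\ell$. Suppose
$$W(t+t')\geq\min\{1,\ p(t)+q(t')\}$$
for a.e. $(t,t')$ with $t+t'\leq\ell$ and $p(t)q(t')>0$. Then $\int_0^\ell W\geq\min\{1,2\gamma\}\,\ell$.
\end{lem}

\begin{proof}
We may assume $\ell=1$ and $\gamma\leq\frac12$. Fix a small $\epsilon>0$. By Lusin's theorem there is a compact set $K_p\subset\{p>0\}\cap(0,1)$, consisting of points of approximate continuity of $p$, such that $p|_{K_p}$ is continuous and $|\{p>0\}\setminus K_p|\leq\epsilon^2$. Choose $K_q$ in the same way. With the convention $\sup\emptyset=0$, put
$$W^*(v)=\sup\big\{\min\{1,p(t)+q(t')\}:t\in K_p,\ t'\in K_q,\ t+t'=v\big\}.$$
By Fubini's theorem and approximate continuity, $W\geq W^*$ a.e. on $[0,1]$.

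Let $L$ be a large integer. For $0\leq i<L$ let $p_i$ be the supremum of $p$ on $K_p\cap[\frac iL,\frac{i+1}L]$, and put
$$A=\bigcup_{i:\,p_i>0}\{iL,\ iL+1,\dots,\ iL+\lceil Lp_i\rceil-1\}.$$
Then $\#(A\cap[0,k))\geq\gamma k-2\epsilon^2L^2$ for $0\leq k\leq L^2$. Let $k_A$ minimize $\#(A\cap[0,k))-(\gamma-\epsilon)k$ in this range. Comparison with $k=0$ gives $k_A\leq2\epsilon L^2$, and minimality gives
$$\#(A\cap[k_A,k_A+k))\geq(\gamma-\epsilon)k,\qquad 0\leq k\leq L^2-k_A.$$
So $(A\cap[k_A,\infty))-k_A+\{0,1\}$ contains $0$, and has at least $(\gamma-\epsilon)k$ elements in $[1,k]$ for these $k$. Define $q_j$ and $B$ from $q$ in the same way. By Theorem \ref{Mann}, the set $S=A+B+\{0,1,2\}$ has at least $2(\gamma-\epsilon)(1-4\epsilon)L^2-O(1)$ elements in $[0,L^2)$.

On the other hand $S$ is a union of strings of consecutive integers, one for each pair $(i,j)$ with $p_iq_j>0$. This string starts at $(i+j)L$ and has at most $L(p_i+q_j)+3$ elements. Hence $\#(S\cap[nL,(n+1)L))\leq LW_n+3$, where
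$$W_n=\sup\big\{\min\{1,p_i+q_j\}:p_iq_j>0,\ i+j\in\{n-1,n\}\big\}.$$
By compactness and continuity, $\limsup_{L\to\infty}W_{\lfloor Lv\rfloor}\leq W^*(v)$ for every $v$. Fatou's lemma gives $\int_0^1W^*\geq2(\gamma-\epsilon)(1-4\epsilon)$. Now let $\epsilon\to0$.
\end{proof}

\section{Profiles}

Theorem \ref{main} will follow from a statement about measures.

\begin{thm}\label{meas}
Suppose $\Phi$ has cinematic curvature. Let $\mu$ be an $s$-Frostman measure on $V$ and $\nu$ a $\beta$-Frostman measure on $U$, with $s>1$ and $\beta>\max\{5-3s,2-s\}$. Then $(\Phi_x)_*\mu$ is absolutely continuous for $\nu$-a.e. $x$.
\end{thm}

We fix $\Phi,\mu,\nu$ until the end of Section \ref{secproof}. The statement is local, so we may assume that $\mu,\nu$ are supported in small squares, and we work on slightly larger squares. After exchanging coordinates if necessary, $\partial_{y_2}\Phi\neq0$ and $\partial_{x_1}\sigma\neq0$ there. Put
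$$\theta=\frac{\partial_{x_2}\sigma}{\partial_{x_1}\sigma}.$$
Since $\nabla_x\cL\sigma=\cL\nabla_x\sigma+(\partial_{y_2}\sigma)\nabla_x\sigma$, the determinant in \eqref{cine} equals $(\partial_{x_1}\sigma)^2\cL\theta$. Thus $\cL\theta\neq0$, while $\cL\Phi=0$. If the squares are small enough, it follows that the maps
\begin{equation}\label{bilip}
y\mapsto(y_1,\Phi(x,y)),\qquad x\mapsto(\sigma(x,y),x_2),\qquad y\mapsto(\Phi(x,y),\theta(x',y))
\end{equation}
are bi-Lipschitz, uniformly in the remaining variables.

For a probability measure $\lambda$ and a finite partition $\cA$, let $\lambda[\cA]$ be the function that assigns to a point the mass of its cell. Write $\vee$ for common refinement.

\begin{lem}\label{typ}
Let $K\geq1$. Each of the following holds outside a set of $\lambda$-measure at most $1/K$.
\begin{enumerate}
\item[(a)] $\lambda[\cB]\geq\lambda[\cA\vee\cB]\geq\lambda[\cA]/(KD)$, if each cell of $\cA$ meets at most $D$ cells of $\cB$.
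\item[(b)] $K\,\lambda[\cA\vee\cB\vee\cC]\,\lambda[\cC]\geq\lambda[\cA\vee\cC]\,\lambda[\cB\vee\cC]$.
\end{enumerate}
\end{lem}

\begin{proof}
Sum the reversed inequality over the cells of $\cA\vee\cB$, or of $\cA\vee\cB\vee\cC$, on which it holds.
\end{proof}

Call two partitions \emph{equivalent} if each cell of either meets $O(1)$ cells of the other. By (a), their masses agree up to a factor $O(K)$ outside a set of measure $2/K$.

For $a,b,c\in[0,1]$ put
\begin{align*}
\mu_a(x,y)&=\mu\{y'\in[y]_a:\ \Phi(x,y')\in[\Phi(x,y)]_1\},\\
\nu_{b,c}(x,y)&=\nu\{x'\in[x]_c:\ \sigma(x',y)\in[\sigma(x,y)]_b\}.
\end{align*}
A triple $(g,m,N)$ of continuous functions is a \emph{profile} if there are a sequence $R\to\infty$ and Borel sets $G_R$, with $\nu\times\mu(G_R)=R^{-o(1)}$, such that
$$\mu([y]_a)=R^{-g(a)+o(1)},\quad\mu_a(x,y)=R^{-m(a)+o(1)},\quad\nu_{b,c}(x,y)=R^{-N(b,c)+o(1)}$$
uniformly in $(x,y)\in G_R$ and in $a,b,c$.

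Call a set depending on $R$ \emph{negligible} if its $\nu\times\mu$-measure is $O(R^{-\epsilon})$ for some fixed $\epsilon>0$. We always apply Lemma \ref{typ} with one of $x,y$ fixed, and with $K$ an arbitrarily small power of $R$. The exceptional set is then negligible. Finitely many negligible sets cannot cover $G_R$, so the inequalities pass to the profile. This gives the following properties.

\begin{enumerate}
\item[(P1)] The functions $g,m,N$ are nondecreasing and $2$-Lipschitz in each variable. Moreover $m$ is $1$-Lipschitz, and $N(b,c)$ is $1$-Lipschitz in $c\in[0,b]$.
\item[(P2)] $g(0)=N(0,0)=0$ and $m(0)\leq1$. Also $g(a)\geq sa$, $m(1)\geq s$ and $N(b,b)\geq\beta b$.
\item[(P3)] If $b\leq b'$ and $c\leq c'$, then $N(b',c')-N(b,c')\leq N(b',c)-N(b,c)$.
\end{enumerate}
Indeed, (P1) and the first half of (P2) follow from (a) by counting cells, using \eqref{bilip}. The second half of (P2) follows from the Frostman conditions, and (P3) is (b).

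\begin{lem}\label{compact}
Any sequence of sets $G_R$ with $\nu\times\mu(G_R)=R^{-o(1)}$ defines a profile, after passing to subsets and to a subsequence. The set of profiles is compact in the uniform norm.
\end{lem}

\begin{proof}
Discard the negligible set where one of the three masses is less than $R^{-10}$ for $a=b=c=1$. Let $k=k(R)$ be a power of $2$ tending slowly to infinity. Sort the points of $G_R$ according to the base $R$ logarithms of the masses, rounded to $\frac1k\Z$, at all parameters in $\frac1k\Z$. There are $R^{o(1)}$ classes, and we keep the largest. Along a subsequence the logarithms converge at all dyadic rational parameters. The limits are Lipschitz by Lemma \ref{typ}(a). Since the masses are monotone in the parameters, the convergence is uniform over all parameters.

A uniform limit of profiles is a profile, by a diagonal argument. So the second claim follows from (P1), (P2) and the Arzel\`a--Ascoli theorem.
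\end{proof}

\section{Lebesgue measure of pinned sets}

In this section we prove a criterion for absolute continuity.

\begin{prop}\label{criterion}
If the conclusion of Theorem \ref{meas} fails, then there is a profile such that for all $0\leq a\leq a'\leq1$ and $(1-2a)_+\leq c\leq1$,
\begin{equation}\label{first}
N(1-a,c)-N(1-a',c)\leq(a'-a)-(m(a')-m(a)).
\end{equation}
\end{prop}

We start with a linear estimate, a single scale form of the argument behind Falconer's exceptional set bound \cite{Fal82}.

\begin{lem}\label{L2}
Let $\psi\in C_0^\infty(\R)$ have mean zero, and let $\Lambda\geq1$. Let $\lambda$ be a finite measure on $[-1,1]\times\R$ giving mass at most $B$ to each axis-parallel $\Lambda^{-1}\times1$ rectangle. Let $\omega$ be a measure on $[-\Lambda,\Lambda]$ giving mass at most $A$ to each unit interval. Then
$$\int\|\psi*(\pi_\zeta)_*\lambda\|_{L^2}^2\,d\omega(\zeta)\lesssim_\psi AB\Lambda\|\lambda\|.$$
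\end{lem}

\begin{proof}
The left side equals $\iint|\widehat\psi(r)|^2|\widehat\lambda(r\zeta,r)|^2\,d\omega(\zeta)\,dr$. By the support condition on $\lambda$,
$$|\widehat\lambda(r\zeta,r)|^2\lesssim\int|\widehat\lambda(\xi,r)|^2(1+|\xi-r\zeta|)^{-4}\,d\xi.$$
Since $1+|\xi|/\Lambda\leq(1+|r|)(1+|\xi-r\zeta|)$ for $|\zeta|\leq\Lambda$,
$$\int(1+|\xi-r\zeta|)^{-4}\,d\omega(\zeta)\lesssim A(1+|r|^{-1})(1+|r|)^2(1+|\xi|/\Lambda)^{-2}.$$
As $\widehat\psi(0)=0$, the left side is therefore
$$\lesssim A\iint|\widehat\lambda(\xi,r)|^2(1+|\xi|/\Lambda)^{-2}(1+|r|)^{-2}\,d\xi\,dr.$$
The integral of $|\widehat\lambda|^2$ over any $\Lambda\times1$ rectangle is $\lesssim\Lambda B\|\lambda\|$. To see this, majorize the rectangle by a function whose Fourier transform is $O(\Lambda)$ and supported in the dual rectangle. Summing over rectangles completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
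Fix an integer $J\geq2$ and put $\epsilon=J^{-2}$. Implicit constants may depend on $J$. Let $R$ run over the large powers of $2^J$.

\smallskip
{\it Step 1: frequency decomposition.} Take $\phi\in C_0^\infty(\R)$ with integral $1$. Put $\psi=\phi-2^{-J}\phi(2^{-J}\cdot)$ and $\psi_R=R\psi(R\,\cdot)$. For a measure $\lambda$, define the signed measure $T_x\lambda$ on $\R$ by
$$\int f\,d(T_x\lambda)=\iint f(\Phi_x(y_1,y_2+h))\,\psi_R(h)\,dh\,d\lambda(y).$$
It is absolutely continuous because $\partial_{y_2}\Phi\neq0$, and $\|T_x\lambda\|\lesssim\|\lambda\|$. The sum of $T_x\mu$ over $R$ telescopes, and converges weakly to $(\Phi_x)_*\mu$ minus an absolutely continuous measure. So the conclusion of Theorem \ref{meas} holds if
\begin{equation}\label{summable}
\sum_R\int\|T_x\mu\|\,d\nu(x)<\infty.
\end{equation}

For fixed $x$, say that a function $W$ \emph{varies slowly} on a square $Q$ if $|W(y)-W(y')|\lesssim R^{-\epsilon}$ whenever $y,y'\in Q$ and $|\Phi_x(y)-\Phi_x(y')|\lesssim R^{-1}$. If $0\leq W\leq1$ varies slowly on $Q$, and $\lambda\geq0$ is carried by $Q$, then
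\begin{equation}\label{comm}
\|T_x(W\lambda)\|\leq|T_x\lambda|(Z)+O(R^{-\epsilon})\|\lambda\|,
\end{equation}
where $Z$ is an $O(R^{-1})$-neighborhood of $\Phi_x(Q\cap\{W\neq0\})$. Indeed, for a large constant $C$ put $\widetilde W(t)=\sup\{W(y):y\in Q,\ |\Phi_x(y)-t|<C/R\}$. Then $\widetilde W=W(y)+O(R^{-\epsilon})$ on the support of $T_x\delta_y$. So $T_x(W\lambda)$ and $\widetilde W\,T_x\lambda$ differ by $O(R^{-\epsilon})\|\lambda\|$ in norm.

\smallskip
{\it Step 2: linearization.} Put $a_j=j/J$ and $c_j=(1-2a_j+1/J)_+$. Let $1\leq j<J$, and let $Q\in\D_{a_j}$ have positive $\mu$-measure and center $y_Q$. Partition the pins into cells $P$ according to
$$\big([x]_{c_j},\ [\sigma(x,y_Q)]_{1-a_{j+1}}\big),$$
and choose a point $x_P$ in each. Divide each $P$ into cells $P'$ according to $[\sigma(x,y_Q)]_{1-a_j}$. We ignore cells of measure zero. For $x\in P'\subset P$ and $y\in Q$, let $p_j(x,y)$ be the power of $2$ with $p_j\leq\nu(P')/\nu(P)<2p_j$.

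Let $\Psi_x(y)$ be the height at which the level curve of $\Phi_x$ through $y$ meets the vertical line through $y_Q$. Then $\Phi_x$ is a bi-Lipschitz function of $\Psi_x$. Write $u=y_1-(y_Q)_1$. On the line $u=0$ we have $\Psi_x=y_2$ and $\partial_{y_1}\Psi_x=-\sigma$. Hence on $2Q$,
$$\nabla_x\Psi_x=-u\nabla_x\sigma(x,y_Q)+O(R^{-2a_j}),\qquad\partial_{y_2}\Psi_x=1+O(R^{-1/J}).$$
Since $c_j+2a_j\geq1+1/J$, it follows that for $x\in P$, $y\in Q$ and $|h|\lesssim R^{-1}$,
\begin{equation}\label{lin}
R\,\Psi_x(y_1,y_2+h)=\pi_{\zeta(x)}(z(y))+Rh+O(R^{-1/J}),
\end{equation}
where
$$z(y)=(R^{a_j}u,\ R\,\Psi_{x_P}(y)),\qquad\zeta(x)=R^{1-a_j}(\sigma(x_P,y_Q)-\sigma(x,y_Q)).$$
Note that $|\zeta(x)|\leq R^{1/J}$. So if $y,y'\in Q$ lie in the same square of $\D_{a_{j+1}}$, then
\begin{equation}\label{comparable}
|\Phi_x(y)-\Phi_x(y')|+R^{-1}\approx|\Phi_{x_P}(y)-\Phi_{x_P}(y')|+R^{-1}.
\end{equation}

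\smallskip
{\it Step 3: the good parts.} For $1\leq j\leq J$ put
$$M_j(x,y)=\int_{[y]_{a_j}}\big(1+R^{1-\epsilon}|\Phi_x(y')-\Phi_x(y)|\big)^{-2}\,d\mu(y').$$
Then $\log M_j(x,\cdot)$ varies slowly on the squares of $\D_{a_j}$. By \eqref{comparable}, $M_{j+1}(x_P,y)\approx M_{j+1}(x,y)$, and $\log M_{j+1}(x_P,\cdot)$ varies slowly, with respect to $x\in P$, on the squares of $\D_{a_{j+1}}$ in $Q$.

Let $\chi(t)=(1-|t|)_+$ and $\chi_0(t)=\min\{1,(1-t)_+\}$. For $1\leq j<J$ put $w_j(x,y)=0$ if $p_j<R^{-10}$, and otherwise
$$w_j(x,y)=\sum_{k=-10\log R}^0\chi\big(\log M_j(x,y)-k\big)\,\chi_0\Big(\log\big(R^{1/J+3\epsilon}p_jM_{j+1}(x_P,y)\big)-k\Big).$$
Then $0\leq w_j\leq1$, and $w_j(x,\cdot)$ varies slowly on the squares of $\D_{a_{j+1}}$. We claim that for $Q\in\D_{a_j}$,
\begin{equation}\label{good}
\int\big\|T_x(w_j(x,\cdot)\mu|_Q)\big\|\,d\nu(x)\lesssim R^{-\epsilon}(\log R)^2\mu(Q).
\end{equation}

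Fix $P$, $k$ and a value $p\geq R^{-10}$ of $p_j$. Let $X$ be the part of $P$ where $p_j=p$. For $x\in X$, the $k$-th term of $w_j(x,\cdot)\mu|_Q$ is $W_x\lambda$, where $W_x=\chi(\log M_j(x,\cdot)-k)$ and $\lambda\leq\mu|_Q$ does not depend on $x$. Apply \eqref{comm}. By Chebyshev's inequality, the set $Z$ has length $\lesssim R^{\epsilon-1}2^{-k}\mu(Q)$. The error in \eqref{lin} and its derivative in $Rh$ are $O(R^{-1/J})$, so dropping it costs $O(R^{-1/J})\mu(Q)$ in total variation. Cauchy--Schwarz now gives
\begin{equation}\label{CS}
\|T_x(W_x\lambda)\|\lesssim\big(R^\epsilon2^{-k}\mu(Q)\big)^{1/2}\,\big\|\psi*(\pi_{\zeta(x)})_*z_*\lambda\big\|_{L^2}+R^{-\epsilon}\mu(Q).
\end{equation}
We apply Lemma \ref{L2} to $z_*\lambda$ and $\omega=\zeta_*(\nu|_X)$, with $\Lambda=R^{1/J}$. By the definition of $X$ we can take $A\approx p\,\nu(P)$. The preimage under $z$ of a $\Lambda^{-1}\times1$ rectangle meets $O(1)$ squares of $\D_{a_{j+1}}$, and $\Phi_{x_P}$ varies by $O(R^{-1})$ on it. So the cutoff $\chi_0$ allows us to take $B\approx2^kp^{-1}R^{-1/J-3\epsilon}$. Hence
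$$\int_X\big\|\psi*(\pi_{\zeta(x)})_*z_*\lambda\big\|_{L^2}^2\,d\nu(x)\lesssim R^{-3\epsilon}2^k\nu(P)\mu(Q).$$
By Cauchy--Schwarz again, the integral of \eqref{CS} over $X$ is $\lesssim R^{-\epsilon}\nu(P)\mu(Q)$. Summing over $P$, $k$ and $p$ proves \eqref{good}.

\smallskip
{\it Step 4: the bad part.} Write
$$1=\sum_{j=1}^{J-1}w_j\prod_{i<j}(1-w_i)+\prod_{i=1}^{J-1}(1-w_i).$$
The factor $\prod_{i<j}(1-w_i)$ varies slowly on each $Q\in\D_{a_j}$, so \eqref{comm} removes it. By \eqref{good},
$$\int\|T_x\mu\|\,d\nu(x)\lesssim R^{-\epsilon/2}+\nu\times\mu\{w_j<1\text{ for all }j\}.$$
The set where some $M_j$ or $p_j$ is below $R^{-10}$ is negligible. Elsewhere, $w_j<1$ implies $R^{1/J+3\epsilon}p_jM_{j+1}(x_P,y)\geq\frac12M_j(x,y)$. So \eqref{summable} holds if
$$G_R=\big\{(x,y):\ p_jM_{j+1}\geq R^{-1/J-4\epsilon}M_j\ \text{ for all }1\leq j<J\big\}$$
is negligible.

Now suppose that the conclusion of Theorem \ref{meas} fails. Then $\nu\times\mu(G_R)=R^{-o(1)}$ along a sequence, and Lemma \ref{compact} gives a profile. Outside a negligible set,
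$$M_j\gtrsim\mu_{a_j},\qquad M_{j+1}\leq R^{2\epsilon}\mu_{a_{j+1}},\qquad p_j\leq R^\epsilon\,\frac{\nu_{1-a_j,c_j}}{\nu_{1-a_{j+1},c_j}}.$$
The first inequality is clear. The second holds because, for fixed $x$, the suprema of $M_{j+1}$ over the cells defining $\mu_{a_{j+1}}$ add up to $O(R^\epsilon)$. For the third, note that $\sigma(\cdot,y)-\sigma(\cdot,y_Q)$ varies by $O(R^{-a_j-c_j})=O(R^{a_j-1})$ on a square of $\D_{c_j}$. So replacing $y_Q$ by $y$ in the definitions of $P$ and $P'$ gives equivalent partitions. We conclude that
$$N(1-a_j,c_j)-N(1-a_{j+1},c_j)+m(a_{j+1})-m(a_j)\leq1/J+7\epsilon.$$
By (P3) we may replace $c_j$ by any larger $c$. Since $c_j$ is nonincreasing in $j$, we can sum to obtain, for $1\leq j\leq j'\leq J$ and $c\geq c_j$,
$$N(1-a_j,c)-N(1-a_{j'},c)+m(a_{j'})-m(a_j)\leq a_{j'}-a_j+7/J.$$
There is such a profile for every $J$. By Lemma \ref{compact} a subsequence converges to a profile, and the limit satisfies \eqref{first}.
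\end{proof}

\section{From slopes to curvatures}

Inequality \eqref{first} bounds the derivative $\partial_1N$ in the first variable. We now use \eqref{cine} to pass to $\partial_2N$.

\begin{prop}\label{second}
Let $(g,m,N)$ be a profile, $0<c<b<1$, and $d=b-c$. Suppose that $N$ is differentiable at $(b,c)$, and that $g,m$ are differentiable at $d$. If $\partial_1N(b,c)<1$ and $q=\max\{m'(d),\,g'(d)-1\}>0$, then
$$\partial_2N(b,c)\leq\big(\partial_1N(b,c)-q\big)_+.$$
\end{prop}

\begin{proof}
Put $h=\partial_1N(b,c)$ and $t=h+\partial_2N(b,c)$. By (P1), $t\leq2$ and $q\leq1$. If the conclusion fails, then $t>0$ and $h<\tau$, with $\tau$ as in \eqref{tau}. Let $\epsilon=(\tau-h)/2$ and take $\eta$ from Lemma \ref{proj}. Fix $e$ with $0<e<\min\{c,d,1-b\}$, so small that for all $e'\in[0,e]$,
\begin{equation}\label{diff}
\begin{aligned}
N(b+e',c+e')-N(b,c)&\geq te'-\eta e/4,\\
N(b+e,c)-N(b,c)&\leq he+\eta e/4,\\
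\max\{m(d+e')-m(d),\ g(d+e')-g(d)-e'\}&\geq qe'-\eta e/4.
\end{aligned}
\end{equation}
Let $G_R$ be the sets defining the profile, and put $\delta=R^{-e}$.

For $Q\in\D_d$ with center $y_Q$, partition the pins into cells $P$ according to $([x]_c,[\sigma(x,y_Q)]_b)$, and choose $x_P\in P$. Write $\theta_0=\theta(x_P,y_Q)$. On $P$ and $Q$ define the uniformly bounded maps
\begin{align*}
z(x)&=\big(R^c(x-x_P)_2,\ R^b(\sigma(x,y_Q)-\sigma(x_P,y_Q))\big),\\
\zeta(y)&=R^d\,\partial_{x_1}\sigma(x_P,y_Q)\,\big(\theta(x_P,y)-\theta_0\big).
\end{align*}
We claim that on $P\times Q$,
\begin{equation}\label{lin2}
R^b\big(\sigma(x,y)-\sigma(x_P,y)\big)=\pi_{\zeta(y)}(z(x))+O(\delta).
\end{equation}
Indeed, the function $f=\sigma(\cdot,y)-\sigma(\cdot,y_Q)$ has $C^2$ norm $O(R^{-d})$. By Taylor expansion of $\sigma(\cdot,y_Q)$,
$$x-x_P=(x-x_P)_2\,(-\theta_0,1)+O(R^{-b}+R^{-2c}).$$
Also
$$\nabla f(x_P)\cdot(-\theta_0,1)=\partial_{x_1}\sigma(x_P,y)(\theta(x_P,y)-\theta_0)=R^{-d}\zeta(y)+O(R^{-2d}).$$
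Therefore $R^b(f(x)-f(x_P))=\zeta(y)z_1(x)+O(R^{-c}+R^{-d})$, which gives \eqref{lin2}.

Let $\lambda=z_*(\nu|_P)/\nu(P)$ and $\omega=\zeta_*(\mu|_Q)/\mu(Q)$. Fix a finite subset of $[0,e]$ containing $0$ and $e$, with gaps at most $\eta e/10$. We claim that for all $e'$ in this set, and all $(x,y)\in G_R$ outside a negligible set,
\begin{align}
\lambda\big([z(x)]_{e'}\big)&\leq R^{-te'+\eta e/2},\label{c1}\\
\big((\pi_{\zeta(y)})_*\lambda\big)\big([\pi_{\zeta(y)}z(x)]_e\big)&\geq R^{-he-\eta e/2},\label{c2}\\
\omega\big([\zeta(y)]_{e'}\big)&\leq R^{-qe'+\eta e/2}.\label{c3}
\end{align}

First fix $y$. By \eqref{bilip} and the bound on $f$, the partition of the pins by $(P,[z(x)]_{e'})$ is equivalent to the one defining $\nu_{b+e',c+e'}$. In particular the partition into cells $P$ is equivalent to the one defining $\nu_{b,c}$. By \eqref{lin2}, the partition by $(P,[\pi_{\zeta(y)}z(x)]_e)$ is equivalent to the one defining $\nu_{b+e,c}$. So \eqref{c1} and \eqref{c2} follow from \eqref{diff}.

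Next fix $x$, which determines a cell $P$ for each $Q$. Let $\cB$ be the partition of the points $y$ by $(Q,[\zeta(y)]_{e'})$, and $\cA$ the partition by $[\Phi_x(y)]_1$. The left side of \eqref{c3} is $\mu[\cB]/\mu[\D_d]$. We use the last map in \eqref{bilip} twice. Each cell of $\cB$ meets $O(R^{e'})$ squares of $\D_{d+e'}$, and each cell of $\cA\vee\cB$ meets $O(1)$ of them. So Lemma \ref{typ} gives, outside a negligible set,
$$\frac{\mu[\cB]}{\mu[\D_d]}\lesssim KR^{e'}\frac{\mu[\D_{d+e'}]}{\mu[\D_d]},\qquad
\frac{\mu[\cB]}{\mu[\D_d]}\leq K\frac{\mu[\cA\vee\cB]}{\mu[\cA\vee\D_d]}\lesssim K^2\,\frac{\mu_{d+e'}}{\mu_d}.$$
Together with \eqref{diff}, this proves \eqref{c3}.

Now fix $P$ and $Q$. Restrict $\lambda$ to the points where \eqref{c1} holds for all our $e'$, and $\omega$ to the points where \eqref{c3} holds for all our $e'$. For large $R$ the restricted measures satisfy the hypotheses of Lemma \ref{proj}. For each $\zeta$ at most $R^{he+\eta e/2}$ intervals of $\D_e$ have the mass required in \eqref{c2}, and they are covered by $\delta^{-\tau+\epsilon}$ intervals of length $\delta$. So the part of $P\times Q$ where \eqref{c1}--\eqref{c3} all hold has measure at most $\delta^\eta\nu(P)\mu(Q)$. Summing over $P$ and $Q$ shows that $G_R$ is negligible, a contradiction.
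\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

We first prove Theorem \ref{meas}. Suppose that it fails, and take the profile from Proposition \ref{criterion}. Choose $\gamma\in(0,s-1)$ with
\begin{equation}\label{gamma}
\beta>\max\{2-3\gamma,\ 1-\gamma\}.
\end{equation}
Let $a_0$ minimize $m(a)-\gamma a$ on $[0,1]$. By (P2), $m(1)-m(0)>\gamma$, so $\ell=1-a_0>0$. We have
\begin{equation}\label{frost}
m(a)-m(a_0)\geq\gamma(a-a_0),\qquad a_0\leq a\leq1.
\end{equation}

We estimate $N(\ell,\ell)$ by following a staircase from $(\ell,\ell)$ down to $(0,0)$. For $n\geq1$ and $0\leq k\leq n$, put $u_k=a_0+k\ell/n$ and $v_k=\min\{1,2u_k\}$. The staircase first goes from $(\ell,\ell)$ to $(1-u_0,1-v_0)$. Then for each $k<n$ it goes from $(1-u_k,1-v_k)$ to $(1-u_{k+1},1-v_k)$, and on to $(1-u_{k+1},1-v_{k+1})$. By \eqref{first} and \eqref{frost}, the steps in the first variable contribute at most $(1-\gamma)\ell$ in total. Hence
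$$N(\ell,\ell)\leq(1-\gamma)\ell+\int_{a_0}^1\partial_2N\big(1-\bar u_n(v),\,1-v\big)\,dv,$$
where $\bar u_n=a_0$ on $(a_0,v_0)$ and $\bar u_n=u_{k+1}$ on $(v_k,v_{k+1})$. Note that $\bar u_n(v)\to\max\{a_0,v/2\}<v$ as $n\to\infty$. For a.e. $v\in(a_0,1)$ define
$$w(v)=1-\limsup_{n\to\infty}\partial_2N\big(1-\bar u_n(v),\,1-v\big).$$
By (P1), $0\leq w\leq1$. By (P2) and Fatou's lemma,
\begin{equation}\label{stair}
\beta\ell\leq N(\ell,\ell)\leq(2-\gamma)\ell-\int_{a_0}^1w(v)\,dv.
\end{equation}
By (P3), $\partial_2N$ is nonincreasing in the first variable. So whenever both sides are defined,
\begin{equation}\label{wlow}
w(v)\geq1-\partial_2N(1-u,1-v)\qquad\text{if }u>\max\{a_0,v/2\}.
\end{equation}

Put $q(d)=(g'(d)-1)_+$ for $d<a_0$, and $q(d)=m'(d)$ for $d>a_0$. Then $0\leq q\leq1$, and $\int_0^dq\geq\gamma d$ for all $d$, by (P2) and \eqref{frost}. We claim that
\begin{equation}\label{kneser}
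w(u+d)\geq\min\{1,\ m'(u)+q(d)\}
\end{equation}
for a.e. $(u,d)$ with $u>a_0$, $d>0$, $u+d<1$ and $m'(u)q(d)>0$.

Suppose first that $d<u$, and put $(b,c)=(1-u,1-u-d)$. By Rademacher's theorem we may assume that $N$ is differentiable at $(b,c)$, and that $g,m$ are differentiable at $u$ and $d$. Since $c\geq(1-2u)_+$, inequality \eqref{first} gives
$$\partial_1N(b,c)\leq1-m'(u)<1.$$
Proposition \ref{second} then gives $\partial_2N(b,c)\leq(1-m'(u)-q(d))_+$. As $u>(u+d)/2$, the claim follows from \eqref{wlow}. If instead $d>u$, then both $u$ and $d$ exceed $a_0$, so $q=m'$ at both points. Then \eqref{kneser} is symmetric in $u$ and $d$, and follows from the first case.

Apply Lemma \ref{sum} to $p=m'(a_0+\cdot)$, $q$ and $W=w(a_0+\cdot)$. It gives $\int_{a_0}^1w\geq\min\{1,2\gamma\}\,\ell$. By \eqref{stair},
$$\beta\leq2-\gamma-\min\{1,2\gamma\}=\max\{2-3\gamma,\ 1-\gamma\}.$$
This contradicts \eqref{gamma} and proves Theorem \ref{meas}.

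Now let $E$ be as in Theorem \ref{main}, and let $1<s'<s$. By Frostman's lemma (see \cite{Mat15}), some compact set $E'\subset E$ carries an $s'$-Frostman measure $\mu$. The function $x\mapsto|\Phi_x(E')|$ is upper semicontinuous, so $F=\{x\in U:|\Phi_x(E')|=0\}$ is a Borel set. It contains the exceptional set of $E$, and $(\Phi_x)_*\mu$ is singular for every $x\in F$. By Theorem \ref{meas} and Frostman's lemma, $\dH(F)\leq\max\{5-3s',2-s'\}$. Letting $s'\to s$ gives the stated bound. The last assertion holds because this bound is less than $s$ when $s>\frac54$. \qed

\section{Proof of Theorem \ref{sharp}}

Here $\sigma=-x_1-2x_2y_1$ and $\cL\sigma=-2x_2$, so the determinant in \eqref{cine} equals $2$.

Put $\gamma=s-1$. Take integers $n_1<n_2<\cdots$ growing so fast that $n_{i-1}=o(n_i)$, and put $k_i=\lfloor\gamma n_i\rfloor$ and $l_i=n_i-i$. We describe points of $[0,1]^2$ by pairs of binary expansions. Say that an expansion is \emph{cut at $k$ in stage $i$} if its digits in the positions $(k,n_i]$ vanish. The number then lies within $2^{-n_i}$ of $2^{-k}\Z$. In stage $i$, say that
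\begin{itemize}
\item $y$ is a \emph{source} if $y_1$ is cut at $k_i$ and $y_2$ is cut at $l_i$;
\item $x$ is a \emph{pin} if $x_1$ is cut at $l_i-k_i$ and $x_2$ is cut at $l_i-2k_i$. When $\gamma\geq\frac12$, the second condition is replaced by $x_2=0$.
\end{itemize}
We may assume that all cuts in stage $i$ lie beyond $n_{i-1}$. If $x$ is a pin and $y$ is a source in stage $i$, then each of $y_2$, $x_1y_1$, $x_2y_1^2$ lies within $O(2^{-n_i})$ of $2^{-l_i}\Z$. Hence $\Phi(x,y)$ lies in a fixed set $D_i$ with
$$|D_i|\lesssim2^{l_i-n_i}=2^{-i}.$$

To bound dimensions from below, choose the unrestricted digits by fair coin tosses. Let $f(n)$ be the number of unrestricted digits in the first $n$ positions of the two coordinates. On each interval $[n_{i-1},n_i]$ the function $f$ is concave. So if $f(n_i)\geq(\alpha-o(1))n_i$, then $f(n)\geq(\alpha-o(1))n$ for all $n$, and the mass distribution principle gives dimension at least $\alpha$.

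For (i), let $E$ be the set of points that are sources in every stage, and $F$ the set of points that are pins in every stage. Both are compact. Since $\Phi(F\times E)\subset D_i$ for all $i$, this set is null. The digit count gives
$$\dH(E)\geq1+\gamma=s,\qquad\dH(F)\geq(1-\gamma)+(1-2\gamma)_+=\max\{5-3s,2-s\}.$$
Covering by squares of side $2^{-n_i}$ shows that both are equalities.

For (ii), take $\gamma=\frac14$. Then sources and pins both have $(\frac54-o(1))n_i$ unrestricted digits in stage $i$. A \emph{test} asks whether a given digit of a given coordinate has a given value. Assign to each stage $i\geq2$ a test on a digit in position at most $n_{i-1}$, so that every test is used infinitely often. Let $E$ be the set of points which, in each stage $i\geq2$, are pins if they pass the test and sources if they fail it. This set is compact. The digit count holds uniformly for all its points, so $\dH(E)\geq\frac54$.

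If $x\neq y$ lie in $E$, then $x$ passes some test that $y$ fails. So $\Phi(x,y)\in D_i$ for infinitely many $i$. By the Borel--Cantelli lemma, $|\Phi_x(E)|=0$ for every $x\in E$. Finally $\dH(E)\leq\frac54$ by Theorem \ref{main}. \qed

\end{document}
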